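\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\la\!\la}
\newcommand{\rra}{\ra\!\ra}
\newcommand{\br}{\mathbf r}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Topologically zero-one $p$-groups]{Residually finite $p$-groups whose closed subgroups are finite or of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F50, 20E18; Secondary 20E07, 20F05}

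\begin{abstract}
For every odd prime $p$ we construct an infinite pro-$p$ group with a dense $2$-generated torsion subgroup $\Gamma$ such that every subgroup of $\Gamma$, finitely generated or not, is finite cyclic or has open closure. No such group exists for $p=2$. This settles the topological form of the problem of residually finite Tarski monsters (Kourovka notebook, Problem~12.43), though not the problem itself. The proof rests on a deformation theory for epimorphisms onto free pro-$p$ groups which survives the addition of power relators.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The subject of this paper}
Ol'shanskii~\cite{Ol} constructed infinite finitely generated groups whose proper subgroups are all finite. A residually finite group has many subgroups of finite index, so the most one can ask of it is that it have no other infinite subgroups. Following Ershov and Jaikin-Zapirain~\cite{EJ}, call an infinite finitely generated torsion group \emph{globally zero-one} if each of its subgroups is finite or of finite index, and \emph{locally zero-one} if this holds for its finitely generated subgroups. Whether a residually finite $p$-group can be globally zero-one is a well-known problem; see \cite[Problem~12.43]{Kou} and \cite[\S13]{Er}.

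The closest result is the theorem of~\cite{EJ} that residually finite locally zero-one $p$-groups exist. It says nothing about infinite locally finite subgroups, and there is a reason for this. The construction disposes of a thin subgroup by making it finite, so finite subgroups may pile up. It also works for $p=2$, where infinite abelian subgroups are unavoidable. To control all subgroups one has to make thin subgroups \emph{large}, by an argument that fails for $p=2$. We give such an argument.

\subsection{Topologically zero-one groups}
\begin{Definition}
An infinite finitely generated $p$-torsion group $\Gamma$ is \emph{topologically zero-one} if it embeds densely in a pro-$p$ group $P$ in such a way that every infinite subgroup of $\Gamma$ has open closure in $P$.
\end{Definition}

Equivalently, $\Gamma$ has a descending chain of finite index normal subgroups $\Gamma_n$ with trivial intersection such that $\sup_n[\Gamma:H\Gamma_n]<\infty$ for every infinite subgroup $H$. The problem above splits into two halves: \emph{a residually finite $p$-group is globally zero-one if and only if it is both locally and topologically zero-one.} Indeed, a subgroup with open closure contains a finitely generated subgroup with the same closure. The first half is realized in~\cite{EJ}. We determine when the second can be.

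\begin{Theorem}\label{main}
Topologically zero-one $p$-groups exist if and only if $p$ is odd. For odd $p$ there is a $2$-generated one in which all finite subgroups are cyclic.
\end{Theorem}

We have not been able to realize both halves in one group, so Problem~12.43 remains open. In particular, we do not claim that $P$ is the full pro-$p$ completion of $\Gamma$.

\subsection{Quotients of flexible groups}
In \S3.1 we define \emph{flexible} epimorphisms from finitely presented pro-$p$ groups onto non-abelian free pro-$p$ groups. Flexibility is a non-degeneracy condition on cup products. Non-abelian free pro-$p$ groups and pro-$p$ completions of orientable surface groups of genus at least $2$ admit such epimorphisms.

\begin{Theorem}\label{general}
Let $p$ be odd, let $G$ be a finitely presented pro-$p$ group with a flexible epimorphism, and let $\Delta$ be a countable dense abstract subgroup of $G$. Then $G$ has an infinite quotient $P$ such that the image $\Gamma$ of $\Delta$ is torsion and every subgroup of $\Gamma$ is finite cyclic or has open closure in $P$.
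\end{Theorem}

If $p$ is an odd regular prime, the maximal pro-$p$ extension of $\mathbb Q(\mu_p)$ unramified outside $p$ has free Galois group of rank $(p+1)/2$ (Shafarevich; see \cite[Ch.~X]{NSW}). Choose a Frobenius element for each prime not above $p$. By Chebotarev's theorem these generate a dense subgroup, and we obtain the following.

\begin{Corollary}
Let $p$ be an odd regular prime. There is an infinite pro-$p$ extension $L/\mathbb Q(\mu_p)$, unramified outside $p$, and a choice of a decomposition group for each prime not above $p$, such that all these groups are finite and any two of them generate a subgroup which is cyclic or open.
\end{Corollary}

\subsection{The method}
The only relators we add are high powers, as in \cite{Os,SP,KS}. Each intermediate group carries a flexible epimorphism $\phi$ from an open subgroup $S$ onto a free pro-$p$ group $T$. The conjugates of $\phi$ map the core of $S$ to a direct power of $T$, and it is there that subgroups are made open. This map has a huge kernel. However, $\phi$ can be deformed so as to detect any given element, and small deformations do not change the closed subgroups of the direct power that concern us. The key step is to restore flexibility after a power relator has been added.

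Several ingredients are adapted from classical ones. The successive approximation in Lemma~\ref{IFT} comes from the theory of Demushkin groups~\cite{La}; for free quotients and residual freeness of these groups see \cite{Wi,SZ}. Torsion is controlled by Serre's argument for aspherical presentations~\cite{Hu}. Section~6 uses the usual commutator trick for subdirect products~\cite{BM}. The equalization of cycle lengths in \S7.1 plays the role of Wise's omnipotence~\cite{Ws}. Our notion should not be confused with that of a topologizable Tarski monster~\cite{KOO}, as those groups have no proper subgroups of finite index.

\subsection{Organization}
Section~2 collects facts on free pro-$p$ groups. Section~3 introduces flexible epimorphisms, and Section~4 deforms them. Section~5 contains the key step. Section~6 gives a criterion for a subgroup to become open. The theorems are proved in Section~7.

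\subsection{Glossary of notation}
\begin{itemize}
\item[$-$] $u\sim v$, independent elements, lifts, regular families: Section~2.
\item[$-$] $Z(\br)$, $X(\br)$, $\omega_z$: dependencies among relators, characters and cup forms; \S3.1.
\item[$-$] Frames and their refinements: \S3.2.
\item[$-$] $T(q)$: the subgroup $\chi^{-1}(q\Zp)$ of $T$; Section~5.
\item[$-$] $\phi_\omega$, $N_\phi$: the conjugates of $\phi$ and their common kernel; Section~6.
\end{itemize}

\section{Preliminaries}

\textbf{Conventions.} Until the last proof, $p$ is odd. Subgroups of pro-$p$ groups are closed and maps are continuous, unless they are called abstract. ``Free'' means free pro-$p$. The letter $T$, with or without decorations, denotes a finitely generated non-abelian free group. We write $\Phi(G)$ for the Frattini subgroup, $\gamma_k(G)$ for the lower central series, $H_1(G)=G/[G,G]$ and $g^h=h^{-1}gh$. An element of $T\setminus\Phi(T)$ is \emph{primitive}.

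We use the following standard facts (see \cite{RZ,Lu}).
\begin{itemize}
\item[(F1)] Subgroups of free groups are free. The centralizer of a non-trivial element is procyclic and malnormal. Hence roots are unique, and two non-trivial normal subgroups of $T$ do not commute.
\item[(F2)] A finitely generated subgroup of $T$ is a free factor of an open subgroup.
\item[(F3)] Let $L$ be a free factor of $T$ and $U$ an open subgroup. For suitable representatives $x$ of $U\backslash T/L$, the free product of the groups $U\cap xLx^{-1}$ is a free factor of $U$.
\item[(F4)] If $T$ has rank $d$ and $T_1$ is open and normal, then $H_1(T_1)\otimes\Qp\cong\Qp\oplus\Qp[T/T_1]^{d-1}$.
\end{itemize}

Let $u,v$ be non-trivial elements of a pro-$p$ group $G$. We write $u\sim v$ in $G$ if $\la u\ra$ meets some $G$-conjugate of $\la v\ra$ non-trivially. We call $u,v$ \emph{independent} in $G$ if their classes in $H_1(G)\otimes\Qp$ are linearly independent. Non-trivial powers of independent elements are independent in every open subgroup containing them.

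Let $U$ be open in $G$ and $g\in G$. For each cycle of $g$ on $U\backslash G$, of length $e$ say, choose a coset $Ux$ in it. The elements $xg^ex^{-1}\in U$ are the \emph{lifts} of $g$ to $U$, and $e$ is the \emph{length} of the lift. Lifts are defined up to conjugacy in $U$, and lifts of lifts are lifts.

A finite family of elements of $T$ is \emph{regular} if its members are pairwise independent and some homomorphism $T\to\Zp$ maps all of them to units.

\begin{Lemma}\label{sep}
Let $a_1,\dots,a_n$ generate maximal procyclic subgroups of $T$, with $a_i\not\sim a_j$ for $i\ne j$. For every sufficiently small open subgroup $U$, the lifts of $a_1,\dots,a_n$ to $U$ are primitive and pairwise independent. There are arbitrarily small $U$ for which they form a regular family.
\end{Lemma}

\begin{proof}
By (F2) and (F3) there is an open normal $T_0$ in which all lifts are primitive. By malnormality, distinct lifts $y,y'$ to $T_0$ satisfy $y\not\sim y'$ in $T_0$. So for $t\in T_0$ the elements $y,y'^t$ do not commute, and by (F2) they are part of a basis of an open subgroup. The same subgroup serves for all nearby $t$. By compactness there is an open normal $T_1\le T_0$ in which powers of $y$ and $y'^t$ are independent for all $y\ne y'$ and all $t\in T_0$.

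Let $U\le T_1$. Lifts of $y$ to $U$ are independent of lifts of $y'$, and the lifts of a single $y$ are part of a basis by (F3). Finally, choose $\chi:U\to\Zp$ vanishing on no lift, and let $p^v$ be the largest power of $p$ dividing one of these values. Then $p^{-v}\chi$ maps all lifts to $\chi^{-1}(p^v\Zp)$ to units.
\end{proof}

\section{Flexible epimorphisms}

\subsection{Definition and basic properties}
Let $E$ be a finitely generated free group and $\br=(r_1,\dots,r_m)$ a tuple of its elements. Let $\Lambda=\Zp[[T]]$, with augmentation ideal $I$ and maximal ideal $\mathfrak m$. Given an epimorphism $f:E\to T$, consider the derivations $\delta:E\to\Lambda$, that is, the maps with $\delta(xy)=\delta(x)+f(x)\delta(y)$. The vectors $\delta(\br)=(\delta(r_i))$ form a right submodule $J(f)$ of $\Lambda^{\oplus m}$.

\begin{Definition}
The epimorphism $f$ is \emph{flexible} (for $\br$) if $I^{\oplus m}\subseteq J(f)$. If in addition $f$ kills every $r_i$, the induced epimorphism $E/\lla\br\rra\to T$ is also called flexible.
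\end{Definition}

Let $Z(\br)$ be the space of all $z\in\Fp^m$ such that $\br^z=\prod r_i^{z_i}$ lies in $\Phi(E)$. Let $X(\br)\subseteq\Hom(E,\Fp)$ consist of the reductions of the homomorphisms $E\to\Zp$ that kill $\br$. It has codimension at most $m$.

Fix a basis $\{e_a\}$ of $E$. Each $u\in\Phi(E)$ has a Magnus expansion $1+\sum c_{ab}(e_a-1)(e_b-1)+\cdots$ in $\Fp[[E]]$. Put $\omega_u(\alpha,\beta)=\sum c_{ab}\alpha(e_a)\beta(e_b)$ for $\alpha,\beta\in\Hom(E,\Fp)$. This form is alternating since $p$ is odd. It is additive in $u$ and natural in $E$. The restriction $\omega_z$ of $\omega_{\br^z}$ to $X(\br)$ depends linearly on $z\in Z(\br)$.

\begin{Lemma}\label{cup}
Suppose that $f(r_i)\in[T,T]$ for all $i$. Let $t_1,\dots,t_d$ be a basis of $T$, and let $\theta_1,\dots,\theta_d\in X(\br)$ be the pullbacks of the dual basis. Then $f$ is flexible if and only if the map
$$Z(\br)^d\to X(\br)^*,\qquad (z_j)\mapsto\sum_j\omega_{z_j}(\theta_j,\cdot)$$
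is injective. In particular, flexibility of such $f$ depends only on $f$ modulo $\Phi(T)$.
\end{Lemma}

\begin{proof}
Put $\overline V=I/I\mathfrak m\cong T/\Phi(T)$. By Nakayama's lemma, $f$ is flexible if and only if $J(f)\cap I^{\oplus m}$ maps onto $\overline V{}^m$.

Every derivation has the form $\delta_\eta+\delta'$, where $\eta\in\Hom(E,\Zp)$, $\delta_\eta(e_a)=\eta(e_a)$ and $\delta'$ has values in $I$. It maps $\br$ into $I^{\oplus m}$ exactly when $\eta$ kills $\br$. Modulo $I\mathfrak m$, the map $\delta'$ is an arbitrary homomorphism $E\to\overline V$. So the vectors $\delta'(\br)$ fill out the annihilator of $Z(\br)$ in $\overline V{}^m$. For $z\in Z(\br)$, Fox calculus gives
$$\sum_i z_i\delta_\eta(r_i)\equiv\delta_\eta(\br^z)\equiv\sum_j\omega_z(\theta_j,\eta)(t_j-1)\pmod{I\mathfrak m}.$$
Thus $f$ is flexible if and only if the transpose of the stated map is onto.
\end{proof}

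\begin{Lemma}\label{IFT}
Let $f$ be flexible and let $B\le\Phi(T)$ be normal in $T$. Let $g_1,\dots,g_m\in[T,T]$ satisfy $f(r_i)\equiv g_i$ modulo $[B,T]$. Then there is a flexible $\psi\equiv f$ modulo $B$ with $\psi(r_i)=g_i$ for all $i$.
\end{Lemma}

\begin{proof}
Let $B'=B^p[B,T]$. Modulo $[B',T]$ the group $[B,T]$ is central of exponent $p$, so $B$ commutes with $\Phi(T)$. Hence $M=B/[B',T]$ is a $\Lambda$-module, and $IM=[B,T]/[B',T]$.

Composing derivations into $\Lambda$ with homomorphisms $\Lambda\to M$ and adding the results, we obtain a derivation $\delta:E\to M$ with $\delta(r_i)=g_if(r_i)^{-1}$. Lift the homomorphism $x\mapsto\delta(x)f(x)$ to $f':E\to T$. Then $f'\equiv f$ modulo $B$ and $f'(r_i)\equiv g_i$ modulo $[B',T]$. By Lemma~\ref{cup}, $f'$ is flexible. Repeat with $B'$ in place of $B$, and so on, and pass to the limit.
\end{proof}

Now let $S=E/\lla\br\rra$ and let $\phi:S\to T$ be flexible. For an open subgroup $T_1\le T$, denote by $E_1$ and $S_1$ its preimages in $E$ and $S$. Then $S_1=E_1/\lla\br_1\rra$, where $\br_1$ consists of the elements $xr_ix^{-1}$, with $x$ in a transversal of $E_1\backslash E$.

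\begin{Lemma}\label{cover}
\begin{itemize}
\item[(a)] The restriction $S_1\to T_1$ is flexible, and so is its composition with any epimorphism $T_1\to T'$.
\item[(b)] We have $\dim Z(\br_1)\le m$, and the order of the torsion subgroup of $H_1(S_1)$ does not depend on $T_1$.
\item[(c)] The preimage in $S$ of a subgroup of infinite index in $T$ is free.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\mathcal C=\Lambda^{\oplus m}/J(\phi)$. Flexibility says that $\mathcal CI=0$. Define $\Lambda_1,I_1,\mathcal C_1$ similarly for the restriction, and let $\mathrm{pr}:\Lambda=\bigoplus_x\phi(x)^{-1}\Lambda_1\to\Lambda_1$ be the projection. By Shapiro's lemma, every derivation $E_1\to\Lambda_1$ is, up to an inner one, of the form $\mathrm{pr}\circ\delta$ for a derivation $\delta:E\to\Lambda$. Also $\delta(xr_ix^{-1})=\phi(x)\delta(r_i)$. Hence $\mathcal C_1\cong\mathcal C$ as $\Lambda_1$-modules. The basis vector of $xr_ix^{-1}$ corresponds to that of $r_i$ multiplied by $\phi(x)^{-1}$, so its class does not depend on $x$. This gives the first claim in (a), and the second is immediate from the definition.

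As $\mathcal C_1I_1=0$, the group $\mathcal C_1$ is the cokernel of the map $\eta\mapsto\eta(\br_1)$ on $\Hom(E_1,\Zp)$. The transposed map has cokernel $H_1(S_1)$, so the two groups have the same torsion. Moreover $Z(\br_1)=\Hom(\mathcal C_1,\Fp)$, so every $z\in Z(\br_1)$ is constant on the conjugates of each $r_i$. This proves (b).

By Hopf's formula $H_2(S_1,\Fp)$ is a quotient of $Z(\br_1)$. If $T_2$ is a proper open subgroup of $T_1$, the map $H_2(S_2,\Fp)\to H_2(S_1,\Fp)$ adds up $[T_1:T_2]$ equal coordinates, so it is zero. A subgroup of infinite index is the intersection of a strictly descending chain of open subgroups. Its preimage therefore has trivial $H_2$ and is free.
\end{proof}

\subsection{Frames}
Let $F$ be a finitely generated free group and
$$G=F/\lla s_1^{q_1},\dots,s_n^{q_n}\rra,$$
where each $q_i$ is a power of $p$, possibly $1$. Let $S$ be an open subgroup of $G$ such that all cycles of $s_i$ on $S\backslash G$ have length $q_i$, for each $i$. Then $S=E/\lla\br\rra$, where $E$ is the preimage of $S$ in $F$ and $\br$ consists of the lifts of the $s_i$ to $E$.

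\begin{Definition}
A \emph{frame} for $G$ is a pair $(S,\phi)$, where $S$ is as above and $\phi:S\to T$ is flexible for $\br$. Given an open subgroup $T_1\le T$ and an epimorphism $\pi:T_1\to T'$, the pair $(\phi^{-1}(T_1),\pi\phi)$ is the \emph{refinement} of $(S,\phi)$ by $\pi$.
\end{Definition}

The choice of lifts is immaterial, since conjugating a relator multiplies a coordinate of $J(\phi)$ by a unit. By Lemma~\ref{cover}(a), a refinement is again a frame.

\begin{Proposition}\label{central}
Suppose that $G$ has a frame.
\begin{itemize}
\item[(a)] The centralizer of every non-trivial element is procyclic.
\item[(b)] If $h$ has infinite order and commutes with $h^g$, then it commutes with $g$.
\item[(c)] Every virtually abelian subgroup of $G$ is procyclic.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $R=\Ker(F\to G)$ and $N=\Ker\phi$. Consider the map of left modules $\Fp[[S]]^m\to\Fp[[S]]^{\operatorname{rk}E}$ given by the Fox derivatives of $\br$. It is injective on $N$-coinvariants. Indeed, a vector $(a_i)$ over $\Fp[[T]]$ in the kernel annihilates $J(\phi)$, so $a_iI=0$ and $a_i=0$. A map of free profinite $\Fp[[N]]$-modules which is injective on coinvariants is injective. Hence $R/\Phi(R)$ is a free $\Fp[[S]]$-module on $\br$. Equivalently, $R/\Phi(R)\cong\Fp[[Y]]$, where $Y=\bigsqcup G/\la s_i\ra$.

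Write $C(\cdot)$ for continuous $\Fp$-valued functions. The dual of the relation sequence is an exact sequence
$$0\to\Fp\to C(G)\to C(G)^{\operatorname{rk}F}\to C(Y)\to0 .$$
If $x\in G$ has order $p$, it gives $H^1(\la x\ra,C(Y))=H^3(\la x\ra,\Fp)=\Fp$. The functions vanishing on the fixed set $Y^x$ form a direct limit of free $\Fp[\la x\ra]$-modules, so $H^1(\la x\ra,C(Y))=C(Y^x)$. Thus $x$ fixes exactly one point of $Y$, and its centralizer lies in a conjugate of some $\la s_i\ra$. So non-trivial torsion elements have finite cyclic centralizers.

By Lemma~\ref{cover}(c), soluble subgroups of $S$ are free, hence procyclic. Let $1\ne h\in S$. Every element of $C_S(h)$ then has a power in $\la h\ra$, so $\phi(C_S(h))$ is procyclic. Thus $C_S(h)$ is free with non-trivial center, and $C_S(h)\cong\Zp$. The group $C_G(h)$ is torsion-free by the previous paragraph, so $C_G(h)\cong\Zp$ by Serre's theorem~\cite{Se}. This proves (a).

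In (b), $g$ normalizes $C_G(h)$. The soluble group $\la g,C_G(h)\ra$ is virtually procyclic, so $g$ induces on $C_G(h)\cong\Zp$ an automorphism of finite $p$-power order. It is trivial because $p$ is odd.

In (c), a non-trivial finite subgroup centralizes a non-trivial element. By (b), an infinite one centralizes a torsion-free abelian open normal subgroup. In both cases (a) applies.
\end{proof}

\section{Deformations}

In this section $\phi:S\to T$ is flexible, $T$ has rank at least $4$, and $N=\Ker\phi$. By Lemma~\ref{cover}(c), $N$ is free. For $k\ge2$, a \emph{$k$-deformation} of $\phi$ is a homomorphism $\psi:S\to T$ congruent to $\phi$ modulo $\gamma_k(T)$. It is flexible by Lemma~\ref{cup}. Our aim is the following.

\begin{Proposition}\label{deform}
Let $T_0$ be an open normal subgroup of $T$ and $S_0=\phi^{-1}(T_0)$. Let $k\geq 2$ be such that $\gamma_k(T)\le T_0$.
\begin{itemize}
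\item[(a)] If $1\ne g\in S$, some $k$-deformation $\psi$ has $\psi(g)\ne1$.
\item[(b)] If $u,v\in S_0$ are non-trivial and $u\not\sim v$ in $S_0$, then for some $k$-deformation $\psi$ the elements $\psi(u),\psi(v)$ are non-trivial and $\psi(u)\not\sim\psi(v)$ in $T_0$.
\end{itemize}
Both conclusions persist under $k'$-deformations of $\psi$ for large $k'$. So any finite number of them can be arranged at once.
\end{Proposition}

For an open normal $T_1\le T$ with preimage $S_1$, put $V=H_1(T_1)\otimes\Qp$, and let $A_1$ be the span of $N$ in $H_1(S_1)\otimes\Qp$. Write $L_j(\cdot)$ for the degree $j$ part of a free Lie algebra. Then $L_j(V)=\gamma_j(T_1)/\gamma_{j+1}(T_1)\otimes\Qp$, and each $n\in\gamma_j(N)$ has an image in $L_j(A_1)$.

\begin{Lemma}\label{first}
Let $\bar w\in V$. For every large $k$ there is $\psi:S\to T$, congruent to $\phi$ modulo $\gamma_k(T_1)$, with the following property. If $n\in\gamma_j(N)$ has non-zero image in $L_j(A_1)$, then $\psi(n)\neq 1$, and $\psi(n)$ is not in the normal closure in $T_1$ of any primitive element of class $\bar w$.
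\end{Lemma}

\begin{proof}
Let $Q=T/T_1$. By (F4) we can write $V=V_0\oplus\Qp[Q]y_1\oplus\Qp[Q]y_2$, where $\bar w\in V_0$ and the last two summands are free. Let $W$ be the span of $y_1,y_2$. Let $\varpi:V\to W$ be the projection killing $V_0$ and all $gy_i$ with $g\ne1$, and extend it to the free Lie algebras. Let $L_k'\subseteq L_k(V)$ be spanned by the monomials with at least one letter in $W$. Then
\begin{equation}\label{die}
\varpi(gL'_k)=0\quad\text{for }1\ne g\in Q.
\end{equation}

\emph{Step 1: the obstruction.} Let $H=\Hom(S_1,\Qp)$ and $\mathcal D=\mathcal C_1\otimes\Qp$, with $\mathcal C_1$ as in Lemma~\ref{cover}. For $\eta\in H$, the vector $\delta_\eta(\br_1)$, taken modulo $I_1^2$, has entries in $V$. It therefore defines an element $c(\eta)\in\mathcal D\otimes V$. The map $c$ is onto, because $S_1\to T_1$ is flexible and derivations with values in $I_1$ contribute zero to $\mathcal D\otimes V$. Let $\mathcal K$ be the kernel of the bracket $V\otimes L'_k\to L_{k+1}(V)$, and put
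$$\mathcal W=\{\lambda\in H\otimes L_k':(c\otimes1)\lambda\in\mathcal D\otimes\mathcal K\}.$$
We view $\lambda$ as a linear map from $H^*=H_1(S_1)\otimes\Qp$ to $L_k'$.

\emph{Step 2: for large $k$, some $\lambda\in\mathcal W$ has $\varpi\lambda$ injective.} Extend scalars to $\overline{\mathbb Q}_p$ and fix $0\ne h\in H^*$. Let $l_k=\dim L_k(W)$. We claim that the map $\lambda\mapsto\varpi\lambda(h)$ on $\mathcal W$ has rank at least $\min(l_k,2l_k-l_{k+1})$.

If $h$ does not vanish on $\Ker c$, this map is onto $L_k(W)$. Otherwise $h$ factors through $c$. Since $c$ is onto, the image then contains $(v^*\otimes\varpi)(\mathcal K)$ for some $0\ne v^*\in V^*$.

Suppose that $v^*|_W\ne0$. The kernel of $W\otimes L_k(W)\to L_{k+1}(W)$ has dimension $2l_k-l_{k+1}$. The map $v^*\otimes\varpi$ is injective on it, because $[y,P]\ne0$ for non-zero $y\in W$ and $P\in L_k(W)$.

Suppose that $v^*|_W=0$, and choose $v$ with $v^*(v)=1$. For $P\in L_k(W)$, the Jacobi identity gives $[v,P]=[y_1,P_1]+[y_2,P_2]$ with $P_i\in L_k'$. Then $v\otimes P-\sum y_i\otimes P_i$ lies in $\mathcal K$ and maps to $P$. The claim follows.

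By Witt's formula $l_k=2^k/k+O(2^{k/2})$, so the rank exceeds $\dim H$ for large $k$. The $\lambda$ with $\varpi\lambda$ non-injective then lie in a proper subvariety of $\mathcal W$. Choose a $\Qp$-point $\lambda$ outside it.

\emph{Step 3: integration.} Let $M=\gamma_k(T_1)/\gamma_{k+2}(T_1)$. Write $\lambda=\sum\eta_a\otimes P_a$, and lift each $P_a$ to $\widetilde P_a\in M\otimes\Qp$. The derivation $\sum\delta_{\eta_a}\widetilde P_a$ of $E_1$ maps $\br_1$ to a vector with entries in $L_{k+1}(V)$. Its class in $\mathcal D\otimes L_{k+1}(V)$ is zero since $\lambda\in\mathcal W$. Subtracting a homomorphism $E_1\to L_{k+1}(V)$ and rescaling $\lambda$, we obtain a derivation $\delta:S_1\to M$ lifting $\lambda$.

Its corestriction $\delta':S\to M$ satisfies $\delta'(n)=\sum_{g\in Q}g^{-1}\delta(gng^{-1})$ for $n\in N$. Lift the homomorphism $\delta'\phi:S\to T/\gamma_{k+2}(T_1)$ to a homomorphism $E\to T$, and apply Lemma~\ref{IFT} with $B=\gamma_{k+1}(T_1)$. We obtain $\psi:S\to T$ with $\psi(N)\le\gamma_k(T_1)$. By \eqref{die}, $\varpi$ maps the class of $\psi(n)$ in $L_k(V)$ to $\varpi\lambda(n)$.

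Linearly independent elements of $L_k(W)$ generate a Lie algebra freely. So for $n$ as in the statement, the class of $\psi(n)$ in $L_{jk}(V)$ is not killed by $\varpi$. If $w$ is primitive of class $\bar w$, then $\varpi$ factors through the Lie algebra of the free group $T_1/\lla w\rra$. Hence $\psi(n)$ survives in that group.
\end{proof}

\begin{Lemma}\label{norm}
Let $u\in S$ with $u=1$ or $\phi(u)\ne1$. Let $M=\gamma_j(N)/\gamma_{j+1}(N)$, and let $n\in\gamma_j(N)$ have class outside $(u-1)M$. If $T_1$ is small enough, then for every $e\ge1$ the element $u^{-e}(un)^e$ has non-zero image in $L_j(A_1)$.
\end{Lemma}

\begin{proof}
Let $Y=\la u\ra$. The group $N\rtimes Y$ is free by Lemma~\ref{cover}(c). So $A=H_1(N)$ and its completed tensor power $A^{\otimes j}$ are free profinite $\Zp[[Y]]$-modules. The Magnus map embeds $M$ in $A^{\otimes j}$ and $M/pM$ in $A^{\otimes j}/p$. If $u\ne1$, it follows that $u$ fixes no non-zero vector of $M/pM$. In either case the coinvariants $M_Y$ are torsion-free.

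The bracketing map $A^{\otimes j}\to M$ is equivariant and multiplies $M$ by $j$. Therefore $n$ is non-zero in $(A^{\otimes j})_Y$. So there are an open $Y'\le Y$ and a $Y$-homomorphism $\beta:A\to B=\Zp[Y/Y']^a$ such that $n$ is non-zero in the torsion-free group $(B^{\otimes j})_Y$. This remains true if $\beta$ is multiplied by a non-zero scalar and then perturbed slightly.

Giving $\beta$ amounts to giving $a$ functionals $A\to\Zp$ invariant under $Y'$. Modulo any $p^b$, they are invariant under an open subgroup $T_2\le T$ containing $\phi(Y')$. The module $A_{T_2}$ is a direct summand of $H_1(\phi^{-1}(T_2))$. By Lemma~\ref{cover}(b), its torsion is killed by some $p^c$ independent of $T_2$. Hence $p^c$ times each functional is congruent modulo $p^b$ to a $T_2$-invariant one.

Taking $b$ large, we may assume that $\beta$ factors through $A_{T_1}$ for all small $T_1$, and $A_{T_1}\otimes\Qp=A_1$. Finally, the image of $u^{-e}(un)^e$ in $(B^{\otimes j})_Y$ is $e$ times that of $n$.
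\end{proof}

\begin{proof}[Proof of Proposition~\ref{deform}]
(a) We may assume that $g\in\gamma_j(N)\setminus\gamma_{j+1}(N)$ for some $j$. Apply Lemma~\ref{norm} with $u=1$, and then Lemma~\ref{first}.

(b) By (a) we may assume that $\phi(u),\phi(v)\ne1$. We may also assume that $\phi(u)\sim\phi(v)$ in $T_0$. After replacing $u,v$ by $p$-adic powers and conjugating in $S_0$, we have $\phi(u)=\phi(v)=a$. Let $C_{T_0}(a)=\la a_0\ra$.

Let $c\in S_0$ run over preimages of representatives of $\la a_0\ra/\la a\ra$. Each $v^c$ lies in $uN$ and is not $N$-conjugate to $u$. By compactness we can choose $c$ in its coset modulo $N$ so that $v^c=un_c$, with $n_c\in\gamma_j(N)$ and $j=j(c)$ maximal. Conjugation by $\gamma_j(N)$ changes the class of $n_c$ by an arbitrary element of $(u-1)M$. So Lemma~\ref{norm} applies to $n_c$.

Choose $T_1\le T_0$, normal in $T$, small enough for Lemma~\ref{norm} (for all $c$) and for Lemma~\ref{sep} (for $a_0\in T_0$). Require also that $T_1\cap\la a_0\ra=\la a^e\ra$ for some $e$. Take $\psi$ from Lemma~\ref{first}, with $\bar w$ the class of $a^e$. The elements $\psi(u)^e$ and $\psi(v^c)^e$ are primitive in $T_1$ and have class $\bar w$.

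Suppose that $\la\psi(v)\ra^t$ meets $\la\psi(u)\ra$ non-trivially for some $t\in T_0$. Then $t$ preserves the line through $\bar w$, so $t\in\la a_0\ra T_1$ by Lemma~\ref{sep}. Thus $t\in\psi(c)\,t_1\la\psi(u)\ra$ for some $c$ and some $t_1\in T_1$. Comparing classes in $V$ and using uniqueness of roots, we see that $t_1$ conjugates $\psi(v^c)^e$ to $\psi(u)^e$. So $\psi(u^{-e}(un_c)^e)$ lies in the normal closure of $\psi(u)^e$ in $T_1$. This contradicts the choice of $\psi$.

Persistence is clear in (a). In (b), Lemma~\ref{sep} gives an open normal subgroup of $T_0$ in which each lift of $\psi(u)$ is independent of each lift of $\psi(v)$. This is an open condition on $\psi$, and it implies the conclusion.
\end{proof}

\section{Key step}

We now kill high powers of the members of a regular family in a flexible way. Given an epimorphism $\chi:T\to\Zp$ and a power $q$ of $p$, put $T(q)=\chi^{-1}(q\Zp)$. If $\chi(g)$ is a unit, then $g^q$ is the only lift of $g$ to $T(q)$.

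\begin{Lemma}\label{rank}
Let $g_1,\dots,g_k$ be a regular family in $T$. There are $\chi$, mapping each $g_i$ to a unit, and a constant $c_0$ with the following property. For every $q$, consider the tuple $\br=(g_1^q,\dots,g_k^q)$ in $T(q)$. Then $\omega_z$ has rank at least $q-c_0$ for all $0\ne z\in Z(\br)$.
\end{Lemma}

\begin{proof}
Let $Z_0=\{z\in\Fp^k:\prod g_i^{z_i}\in\Phi(T)\}$. Over a field of characteristic $p$, consider the group of invertible upper triangular $3\times3$ matrices $b$ with $b_{11}=b_{33}=1$. If $b_{22}\ne1$, put
$$\kappa(b)=b_{13}-\frac{b_{12}b_{23}}{b_{22}-1}.$$
This is a class function, and $b$ is conjugate to $\operatorname{diag}(1,b_{22},1)(1+\kappa(b)E_{13})$. In particular $\kappa(b^n)=n\kappa(b)$.

\emph{Step 1: choosing $\chi$.} Let $O=\Fp[[H_1(T)]]$, a power series ring, and write $\bar t$ for the image of $t\in T$ in $O$. Let $0\ne z\in Z_0$, say with $z_1\ne0$. As $g_1$ is primitive, there is a representation $\sigma$ of $T$ by such matrices over $O$, with $\sigma(t)_{22}=\bar t$ and $\sigma(g_1)_{12}=\sigma(g_1)_{23}=1$. By independence, the prime $\bar g_1-1$ divides no other $\bar g_i-1$. So the sum
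\begin{equation}\label{pole}
\sum_i z_i\,\kappa(\sigma(g_i))
\end{equation}
has a pole along this prime and is non-zero. Multiply it by $\prod(\bar g_i-1)$, and let $0\ne f\in O$ be the product of the results over all $z$.

Fix $\chi_0:H_1(T)\to\Fp$ vanishing on no $g_i$. The primitive elements $h\in\Ker\chi_0$ give infinitely many distinct primes $(h-1)$ of $O$. So $f$ survives in $\Fp[[H_1(T)/\la h\ra]]$ for one of them. Repeat this until the rank is one. We obtain $\chi$, with all $\chi(g_i)$ units, such that $f$ survives under the map $O\to\Fp[[\zeta-1]]$, $\bar t\mapsto\zeta^{-\chi(t)}$. Thus for each $0\ne z\in Z_0$, the sum \eqref{pole} is non-zero for some representation $\sigma$ over $\Fp((\zeta-1))$ with $\sigma(t)_{22}=\zeta^{-\chi(t)}$.

\emph{Step 2: coordinates.} Raising $g_i$ to a unit power only rescales the coordinate $z_i$, so assume that $\chi(g_i)=1$. Choose a basis $x,e_1,\dots,e_d$ of $T$ with $\chi(x)=1$ and $\chi(e_a)=0$, and write $g_i=n_ix$. The group $\Ker\chi$ is free on the elements $x^le_ax^{-l}$, $l\in\Zp$. Recording $l$ by $\zeta^l$, we encode the linear and quadratic Magnus coefficients of $n_i$ by series
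$$\alpha_{i,a}(\zeta)\in\Fp[[\zeta-1]],\qquad\beta_{i,ab}(\zeta_1,\zeta_2)\in\Fp[[\zeta_1-1,\zeta_2-1]].$$
Fix $0\ne z\in Z_0$ and put
$$P_{ab}(\zeta)=\sum_iz_i\bigl((\zeta-1)\beta_{i,ab}(\zeta,\zeta^{-1})+\alpha_{i,a}(\zeta)\alpha_{i,b}(\zeta^{-1})\bigr).$$
After conjugation, the representation from Step~1 has the form
$$\sigma(x)=\operatorname{diag}(1,\zeta^{-1},1)(1+wE_{13}),\qquad\sigma(e_a)=1+u_aE_{12}+v_aE_{23}+w_aE_{13}.$$
Conjugation by $\sigma(x)^l$ multiplies $E_{12}$ by $\zeta^l$ and $E_{23}$ by $\zeta^{-l}$. Substituting into the Magnus expansion, we find that \eqref{pole} equals $(\zeta-1)^{-1}\sum u_av_bP_{ab}$. The terms with $w$ and $w_a$ drop out because $z\in Z_0$. Hence some $P_{ab}$ is non-zero.

\emph{Step 3: the rank.} The group $T(q)$ has the basis $x^q$, $x^le_ax^{-l}$ ($0\le l<q$), and
$$g_i^q=n_i\cdot xn_ix^{-1}\cdots x^{q-1}n_ix^{1-q}\cdot x^q.$$
The linear terms show that $Z(\br)=Z_0$. Identify $q\times q$ matrices with elements of $\Fp[\zeta_1,\zeta_2]/(\zeta_1^q-1,\zeta_2^q-1)$, and let $D=\sum_{l<q}(\zeta_1\zeta_2)^l$. The $(a,b)$ block of the matrix of quadratic coefficients of $g_i^q$ is
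$$D\,\beta_{i,ab}(\zeta_1,\zeta_2)+\alpha_{i,a}(\zeta_1)\alpha_{i,b}(\zeta_2)\sum_{l<l'<q}\zeta_1^l\zeta_2^{l'}.$$
The block of $\br^z$ is the combination of these with coefficients $z_i$, up to a matrix of rank at most $k$.

Now $D\zeta_1\zeta_2=D$, and $(\zeta_1-1)\sum_{l<l'}\zeta_1^l\zeta_2^{l'}$ differs from $D$ by a matrix of rank one. So $\zeta_1-1$ times the block of $\br^z$ equals $D\,P_{ab}(\zeta_1)$, up to rank $2k$. The last matrix has rank at least $q-\operatorname{ord}_{\zeta-1}P_{ab}$. Restricting the form to $X(\br)$ lowers its rank by at most $2k$.
\end{proof}

\begin{Theorem}\label{key}
Let $T$ be an open subgroup of $T^*$, let $g_1,\dots,g_k$ be a regular family in $T$, and let $\chi$ be as in Lemma~\ref{rank}. If $k=0$, then $\chi$ may be any epimorphism. Fix $n$, and let $q$ be sufficiently large. Suppose that we are given $n$ subspaces of $T(q)/\Phi(T(q))$, each of dimension at least $\sqrt q$. Then there is an epimorphism $\pi$ from $T(q)$ onto a free group $T'$ of rank $4$ such that
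\begin{itemize}
\item[(i)] $\pi$ kills the tuple $\br=(g_i^q)$ and is flexible for it;
\item[(ii)] $\pi$ maps each of the given subspaces onto $T'/\Phi(T')$;
\item[(iii)] no element of $T^*\setminus T(q)$ normalizes both $T(q)$ and $\pi^{-1}(\Phi(T'))$.
\end{itemize}
\end{Theorem}

\begin{proof}
Add the whole space to the given ones. Let $Z=Z(\br)$ and $X=X(\br)$. Let $\mathcal T$ be the set of elements of order $p$ in $N_{T^*}(T(q))/T(q)$, so that $|\mathcal T|=O(q)$. We choose $\theta_1,\dots,\theta_4\in X$ in turn, subject to the following conditions on $\theta_j$.
\begin{enumerate}
\item $\omega_z(\theta_i,\theta_j)=0$ for all $z\in Z$ and $i<j$.
\item For $0\ne z\in Z$, the functional $\omega_z(\theta_j,\cdot)$ is not in the span of the $\omega_{z'}(\theta_i,\cdot)$ with $z'\in Z$ and $i<j$.
\item $\theta_1,\dots,\theta_j$ are linearly independent on each given subspace.
\item For $\tau\in\mathcal T$, the vector $\tau\theta_1-\theta_1$ is not in the span of $\theta_1,\dots,\theta_j$.
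\end{enumerate}

Condition (1) defines a subspace of codimension at most $3k$. Condition (2) excludes at most $p^k$ subspaces of codimension at least $q-c_0-3k$. Condition (3) excludes $n+1$ subspaces of codimension at least $\sqrt q-k-3$. For $j=1$, condition (4) says that $\tau\theta_1\ne\theta_1$. As $T(q)$ has index $p$ in the free group $\la T(q),\tau\ra$, its Frattini quotient contains a free $\Fp[\la\tau\ra]$-module of rank at least $q/p$. So (4) excludes $O(q)$ subspaces of codimension at least $q/p-k$. For $j>1$ it excludes $O(q)$ vectors. The excluded part of $X$ has density tending to zero, so the choice is possible.

Lift the $\theta_j$ to homomorphisms to $\Zp$ killing $\br$, and let $f:T(q)\to T'$ induce them on abelianizations. Then $f$ is onto by (3), and flexible by (2) and Lemma~\ref{cup}. Let
$$M=[T',T']/[\Phi(T'),T']=\textstyle\bigwedge^2(T'/\Phi(T')).$$
By (1), the vector $f(\br)\in M^k$ is annihilated by $Z$. So it equals $\mu(\br)$ for a homomorphism $\mu:T(q)\to M$. Dividing $f$ by $\mu$ and lifting, we may assume that $f$ maps $\br$ into $[\Phi(T'),T']$. Lemma~\ref{IFT} with $B=\Phi(T')$ now gives $\pi$ with (i). Properties (ii) and (iii) follow from (3) and (4).
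\end{proof}

An epimorphism from an open subgroup of $T^*$ onto a free group will be called \emph{asymmetric} if it satisfies (iii). This depends only on the epimorphism modulo $\Phi(T')$.

\begin{Lemma}\label{asym}
Let $\pi:T_1\to T'$ be asymmetric, let $C$ be the core of $T_1$ in $T^*$, and let $t\in T^*\setminus T_1$. Then there is $u\in C$ with $\pi(tut^{-1})=1$ and $\pi(u)\ne1$.
\end{Lemma}

\begin{proof}
Let $N_0=C\cap\Ker\pi$. If the claim fails, then $N_0^t\le N_0$. Since $N_0$ has finitely many conjugates, $t$ normalizes it. So the normalizer of $N_0$ properly contains $T_1$, and therefore contains some $\tau\notin T_1$ normalizing $T_1$. But $\Ker\pi$ consists of the elements of $T_1$ having finite order modulo $N_0$. So $\tau$ normalizes $\Ker\pi$, contrary to (iii).
\end{proof}

\section{Making subgroups open}

Let $(S,\phi)$ be a frame for $G$, let $\Omega=S\backslash G$, and let $K$ be the core of $S$. For $\omega=Sx_\omega$ define $\phi_\omega:K\to T$ by $\phi_\omega(h)=\phi(x_\omega hx_\omega^{-1})$. Together these maps give $\rho_\phi:K\to T^\Omega$. Its kernel $N_\phi$ is the core of $\Ker\phi$ in $G$, and it can only grow under refinement.

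\begin{Definition}
The \emph{$\phi$-index} of a subgroup $H\le G$ is $[G:HN_\phi]$. The frame is \emph{standard} if $T$ has rank $4$ and $\rho_\phi(K)\supseteq\gamma_c(T)^\Omega$ for some $c$.
\end{Definition}

\begin{Lemma}\label{stable}
Suppose that $(S,\phi)$ is standard and $H$ has finite $\phi$-index. If $k$ is large and $\psi$ is a $k$-deformation of $\phi$, then $(S,\psi)$ is standard and the $\psi$-index of $H$ equals its $\phi$-index.
\end{Lemma}

\begin{proof}
The Frattini subgroups of $\rho_\phi(K)$ and $\rho_\phi(H\cap K)$ are open in $\rho_\phi(K)$. So they contain $\gamma_k(T)^\Omega$ for large $k$. As $\rho_\psi\equiv\rho_\phi$ modulo this subgroup, $K$ and $H\cap K$ have the same images under $\rho_\psi$ as under $\rho_\phi$.
\end{proof}

We use the following familiar fact. If a subgroup of $D^n$ maps onto every pair of factors, then it contains $\gamma_n(D)^n$. To see this, take an iterated commutator of elements with arbitrary $i$-th coordinates, the $j$-th of which is trivial in the $j$-th coordinate ($j\ne i$).

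\begin{Lemma}\label{normal}
Let $B\ne1$ be a normal subgroup of $T$. Then $T$, presented with no relators, has a standard frame $(T_2,\pi)$ with $T_2\ne T$ in which $B$ has finite $\pi$-index.
\end{Lemma}

\begin{proof}
By (F1)--(F3), $B$ contains two members $b_1,b_2$ of a basis of an open normal subgroup $T_0$. Let $T_1$ be a deep term of the Frattini series of $T_0$, and put $Q_0=T_0/T_1$ and $Q=T/T_1$. By compactness we may assume that all elements of order $p$ in $Q$ lie in $Q_0$.

Let $Y$ be the image of $B\cap T_1$ in $T_1/\Phi(T_1)$. By (F3), it contains the permutation modules $\Fp[Q_0/\la b_i\ra]$. The retraction onto $\la b_1\ra$ that kills $b_2$ descends to $Q_0$. So no non-trivial element of $Q_0$ is conjugate into both $\la b_1\ra$ and $\la b_2\ra$. These two subgroups have equal orders, hence index at least $|Q_0|^{1/2}$. Thus each element of order $p$ acts freely on one of the two coset spaces. Since $(g-1)^p=g^p-1$, the operator $g-1$ has rank at least $\frac12|Q_0|^{1/2}$ on $Y$ for all $1\ne g\in Q$.

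Choose $\chi_1,\dots,\chi_5\in\Hom(T_1,\Fp)$ at random. For $g\ne1$, a given non-trivial combination of the ten functionals $\chi_i,\chi_i\circ g$ vanishes on $Y$ with probability at most $p^{-|Q_0|^{1/2}/2}$. There are fewer than $p^{10}|Q|$ such events. So for deep $T_1$ we can avoid them all.

Let $D$ be the free pro-$p$ product of five groups of order $p$, and let $T_1\to D$ induce the $\chi_i$. Its conjugates map $B\cap T_1$ to a subgroup of $D^Q$ which maps onto each pair of factors. This subgroup is open, because nilpotent quotients of $D$ are finite.

Let $D_0$ be the kernel of a map $D\to\mathbb Z/p$ which is non-trivial on each free factor. It is free, and $D_0/\Phi(D_0)$ is a sum of four copies of the augmentation ideal of $\Fp[D/D_0]$. Choose a functional on each copy that does not vanish on the socle. As $p\ge3$, these four functionals and their translates by any non-trivial element of $D/D_0$ are eight independent functionals. Let $D_0\to T'$ induce the four functionals, with $T'$ free of rank $4$. Its conjugates map $D_0$ onto a subgroup of $(T')^p$ containing $\gamma_p(T')^p$.

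Let $T_2$ be the preimage of $D_0$ and $\pi:T_2\to T'$ the composite map, and let $C$ be the core of $T_2$. Then $\rho_\pi(C)$ and $\rho_\pi(B\cap C)$ are open in the image of $D_0^Q$, which contains $\gamma_p(T')^{[T:T_2]}$. Both assertions follow.
\end{proof}

\begin{Definition}
A subgroup $H\le G$ is \emph{full} if $\phi(S\cap xHx^{-1})=T$ for all $x\in G$. It \emph{separates} a coset $\omega$ from a coset $\omega'$ if some $h\in H\cap K$ has $\phi_\omega(h)\ne1$ and $\phi_{\omega'}(h)=1$.
\end{Definition}

Fullness is preserved by refinements and deformations.

\begin{Proposition}\label{criterion}
Suppose that $H$ is full and separates each coset from every other. Then the frame has a standard refinement $(S',\phi')$, with $S'\ne S$, in which $H$ has finite $\phi'$-index.
\end{Proposition}

\begin{proof}
Fix $\omega$. For $\omega'\ne\omega$, the group $\phi_\omega(H\cap\Ker\phi_{\omega'})$ is a non-trivial normal subgroup of the open subgroup $\phi_\omega(H\cap K)$. By (F1), an iterated commutator of all these groups is non-trivial. It lies in
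$$B_\omega=\phi_\omega\Bigl(H\cap\bigcap_{\omega'\ne\omega}\Ker\phi_{\omega'}\Bigr).$$
Since $H$ is full, $B_\omega$ is normal in $T$. So $B=\bigcap B_\omega$ is non-trivial and normal, and $\rho_\phi(H\cap K)\supseteq B^\Omega$.

Refine by the map $\pi$ of Lemma~\ref{normal}. Let $C$ be the core of $T_2$ and $K'$ the new core in $G$. Then
$$\rho_\pi(B\cap C)^\Omega\le\rho_{\phi'}(H\cap K')\le\rho_{\phi'}(K')\le\rho_\pi(C)^\Omega.$$
The first group is open in the last, so it contains a term of the lower central series of the ambient direct power.
\end{proof}

\begin{Corollary}\label{restore}
Consider the refinement of a frame $(S,\phi)$ by an asymmetric epimorphism.
\begin{itemize}
\item[(a)] A subgroup which is full for $(S,\phi)$ separates any two distinct new cosets contained in the same coset of $S$.
\item[(b)] If $(S,\phi)$ is standard, the new frame has a standard refinement with a strictly smaller subgroup.
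\end{itemize}
\end{Corollary}

\begin{proof}
For a full subgroup $H$, each $\phi_\omega(H\cap K)$ is open in $T$. It therefore contains a power of the element given by Lemma~\ref{asym}. This proves (a).

For (b), apply Proposition~\ref{criterion} to $H=G$. By (a), it suffices to separate new cosets lying over distinct $\omega,\omega'$. The group $K$ has elements with trivial $\omega'$-coordinate and arbitrary $\omega$-coordinate in $\gamma_c(T)$. No epimorphism from an open subgroup of $T$ onto a non-abelian free group kills its intersection with $\gamma_c(T)$. So a power of one of these elements works.
\end{proof}

\section{Proofs of the main results}

We keep $F$ fixed and identify subgroups of $F$ with their images in $G$. A \emph{stage} consists of a group $G$ as in \S3.2, a standard frame $(S,\phi)$, and finitely many \emph{marked} subgroups of $F$ of finite $\phi$-index. A \emph{successor} of a stage is a stage with the following properties:
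\begin{itemize}
\item it retains all relators and marked subgroups;
\item the preimage of $S$ in $F$ has become strictly smaller;
\item the indices of the marked subgroups have not increased.
\end{itemize}
Refinements do not increase these indices. By Lemma~\ref{stable}, sufficiently deep deformations of standard frames preserve them, and all deformations below are taken that deep.

\subsection{Making an element torsion}

\begin{Proposition}\label{torsion}
For every $g\in F$, every stage has a successor in which $g$ has finite order.
\end{Proposition}

\begin{proof}
If $g$ already has finite order in $G$, apply Proposition~\ref{criterion} to $H=G$. Otherwise let $s\in F$ map to a generator of $C_G(g)$. By Proposition~\ref{central}(b), distinct lifts $u,v$ of $s$ to an open subgroup of $G$ satisfy $u\not\sim v$ in that subgroup.

\emph{Step 1: separating the lifts.} Deform $\phi$ so that it kills no lift $u$ of $s$ to $S$. Choose an open normal $T_0\le T$ such that each $T_0\cap C_T(\phi(u))$ lies in $\la\phi(u)\ra$ and is a free factor of $T_0$. Then the lifts of $s$ to $\phi^{-1}(T_0)$ map to primitive elements of $T_0$. By Proposition~\ref{deform}(b), after a further deformation they are still primitive and no two are related by $\sim$ in $T_0$.

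For an open $U\le T_0$, call the images of the lifts of $s$ to $\phi^{-1}(U)$ the \emph{$s$-elements} of $U$. Each inherits a length. By Lemma~\ref{sep} there is $U_1$ whose $s$-elements form a regular family, and such that the $s$-elements of every open subgroup of $U_1$ are pairwise independent.

\emph{Step 2: equalizing the lengths.} Theorem~\ref{key} gives an open $U_2\le U_1$ and an epimorphism $U_2\to T'$ which kills the $s$-elements $h_i$ of $U_2$ and is flexible for them. Let $\ell_i$ be the length of $h_i$. Choose $T''$ of index $p$ in $T'$ and $t\in T'\setminus T''$, and let $U_3$ be the preimage of $T''$. By flexibility there is a derivation $\delta:U_2\to\Zp[[T']]$ with
$$\delta(h_i)=\ell_i\,(1+t+\dots+t^{p-1}-p).$$
Project to $\Zp[T'/T'']$, take the coefficient of $1$, and restrict to $U_3$. This gives a homomorphism $\chi_3:U_3\to\Zp$. Its value on each $s$-element of $U_3$ is the length of that element multiplied by $1$ or $1-p$.

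Put $\ell=\max\ell_i$ and $U_4=\chi_3^{-1}(\ell\Zp)$. All $s$-elements $g_1,\dots,g_k$ of $U_4$ have length $\ell$, and $\ell^{-1}\chi_3$ maps them to units. So they form a regular family.

\emph{Step 3: adding the relator.} We apply Theorem~\ref{key} to this family, with $T^*=T$. Let $U=U_4(q)$ with $q$ large, and let $S'=\phi^{-1}(U)$. All cycles of $s$ on $S'\backslash G$ have length $\ell q$. Let $\br$ be the tuple of relators of $S'$, and $\br'$ the tuple of the $k$ lifts of $s$ to the preimage of $S'$ in $F$. We may assume that $\phi$ maps $\br'$ to $(g_i^q)$.

By Lemmas~\ref{cup} and~\ref{cover}, $\dim Z(\br)\le m$ with $m$ independent of $q$, and the map
$$Z(\br)\otimes\Hom(U,\Fp)\to X(\br)^*,\qquad z\otimes\theta\mapsto\omega_z(\theta,\cdot)$$
is injective. The subspace $X(\br,\br')$ has codimension at most $k$ in $X(\br)$. So the kernel $\mathcal N$ of the composite map to $X(\br,\br')^*$ has dimension at most $k$. Hence $\mathcal N\subseteq Z(\br)\otimes\Theta$ for a subspace $\Theta$ of dimension at most $km$.

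Take $\pi:U\to T'$ from Theorem~\ref{key}, with the annihilator of $\Theta$ as the given subspace. The span of its characters $\theta_1,\dots,\theta_4$ then meets $\Theta$ trivially.

We claim that $\pi\phi$ is flexible for $(\br,\br')$. Suppose that $\sum\omega_{z_j}(\theta_j,\cdot)$ vanishes on $X(\br,\br')$, where $z_j=(z_j^0,z_j^1)\in Z(\br,\br')$. The map $\phi$ kills $\br$, and it pulls $X(g_1^q,\dots,g_k^q)$ back into $X(\br,\br')$. So all $z_j^1$ vanish, by the flexibility of $\pi$. Then $\sum z_j^0\otimes\theta_j$ lies in $\mathcal N$, and all $z_j^0$ vanish by the choice of $\pi$. The claim follows from Lemma~\ref{cup}.

Thus $\pi\phi$ defines a frame for $G/\lla s^{\ell q}\rra$, where $g$ has finite order. The new relator lies in $N_{\pi\phi}$, so adding it affects neither the indices nor the images in direct powers. The refinement given by Corollary~\ref{restore}(b) is the required successor.
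\end{proof}

\subsection{Making a subgroup open}

\begin{Proposition}\label{open}
Given a stage and a subgroup $H$ whose image in $G$ is not procyclic, there is a successor in which $H$ is marked.
\end{Proposition}

\begin{proof}
\emph{Step 1: making $H$ full.} Up to conjugacy in $S$ there are finitely many groups $S\cap xHx^{-1}$, and they are non-abelian by Proposition~\ref{central}(c). Deform $\phi$ so that their images are non-abelian. By (F2) and (F3) there are an open normal $T_0\le T$ and finitely many non-abelian free factors $L_i$ of $T_0$ such that each $\phi(S\cap xHx^{-1})$ contains a $T_0$-conjugate of some $L_i$.

Choose an epimorphism $\chi:T_0\to\Zp$ vanishing on no $L_i$. The groups $T_0(q)\cap L_i^t$, $t\in T_0$, fall into boundedly many $T_0(q)$-conjugacy classes. They are free factors of $T_0(q)$ whose ranks grow linearly in $q$. Theorem~\ref{key} with $k=0$ and $T^*=T$ gives an asymmetric $\pi$ which is onto on each of them. After refining by $\pi$ and applying Corollary~\ref{restore}(b), we may assume that the frame is standard and $H$ is full.

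\emph{Step 2: generic elements of $H$.} For an open normal subgroup $U\le K$ of $G$, let $Y_U$ be the span of $H\cap U$ in $H_1(U)\otimes\Qp$. Since $H$ is full, $\dim Y_U\ge2$. We claim that for some $U$, no $g\in G\setminus K$ fixes $Y_U$ pointwise.

The closed sets of such $g$ decrease with $U$. So if the claim fails, one $g\notin K$ fixes every $Y_U$. Let $h\in H\cap K$. If $[h,h^g]\ne1$, then Proposition~\ref{deform}(a) and (F2) show that powers of $h$ and $h^g$ are independent in a small $U$, which is impossible. By Proposition~\ref{central}(b), $g$ therefore centralizes the non-abelian group $H\cap K$. This contradicts Proposition~\ref{central}(a).

Fix $U$ as in the claim. Since $p$ is odd, no $g\notin K$ acts on $Y_U$ by a scalar. Let $i$ run over the ordered pairs of distinct cosets. Avoiding finitely many proper subvarieties, choose $h_i\in H\cap U$ such that $h_i^g$ and $h_j$ are independent in $U$ unless $i=j$ and $g\in K$. Then no two of the elements $x_\omega h_ix_\omega^{-1}$ are related by $\sim$ in $S$. After a deformation, the elements $\phi_\omega(h_i)$ are non-trivial and no two are related by $\sim$ in $T$.

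\emph{Step 3: separating the cosets.} Let $a_{\omega,i}$ generate the centralizer of $\phi_\omega(h_i)$ in $T$. By Lemma~\ref{sep} and Theorem~\ref{key}, there is an asymmetric epimorphism $\pi:T_1\to T'$ which kills the lifts of all $a_{\omega,i}$ to $T_1$ and is flexible for them. By Lemma~\ref{IFT} with $B=[T',T']$, we may change $\pi$ so that these lifts take arbitrary values in $\gamma_3(T')$, and $\pi$ remains asymmetric. For $i=(\omega,\omega')$, give non-trivial values to the lifts of $a_{\omega,i}$ and trivial values to the lifts of $a_{\omega',i}$.

In the refinement by $\pi$, a power of $h_i$ separates every coset over $\omega$ from every coset over $\omega'$. The remaining pairs are separated by Corollary~\ref{restore}(a). Proposition~\ref{criterion} completes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{general}]
The given flexible epimorphism is a frame with $S=G$ and all $q_i=1$. There is only one coset, so Proposition~\ref{criterion} gives a standard refinement. This is our first stage.

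Enumerate the elements of $\Delta$ and the pairs of elements of $\Delta$ in one sequence, and lift them to $F$. At an element, apply Proposition~\ref{torsion}. At a pair, apply Proposition~\ref{open} to the subgroup it generates, unless this subgroup is procyclic in the current group.

Let $K_n\le F$ be the preimage of the core of $S$ at the $n$-th stage, and put $P=F/\bigcap K_n$. The $K_n$ descend and have unbounded index, so $P$ is infinite. Every relator lies in all $K_n$, so $P$ is a quotient of the group of every stage. In particular, the image $\Gamma$ of $\Delta$ is torsion.

If $H$ is marked at some stage, then from that stage on $[F:HK_n]$ is bounded by the index of $H$ at that stage. So the image of $H$ in $P$ is open. Therefore any two elements of $\Gamma$ generate either an open subgroup of $P$ or a procyclic one. In the latter case the subgroup is finite, as it is generated by torsion elements.

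Thus an abstract subgroup of $\Gamma$ whose closure is not open is a locally cyclic $p$-group. Being residually finite, it is finite cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For odd $p$, apply Theorem~\ref{general} to the free pro-$p$ group of rank $2$ and the abstract subgroup generated by a basis.

Suppose that $\Gamma$ is a topologically zero-one $2$-group. By a theorem of Held~\cite{He}, every infinite $2$-group has an infinite abelian subgroup. Its closure is abelian and open. So $\Gamma$ is a finitely generated virtually abelian torsion group, hence finite, a contradiction.
\end{proof}

\end{document}
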